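\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[C*-algebras with the AP and without the BAP]{C*-algebras with the approximation property and without the bounded approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Grothendieck's approximation property does not imply the bounded approximation property for C*-algebras or for preduals of von Neumann algebras. The reduced C*-algebra and the Fourier algebra of $\Z^2\rtimes \SL_2(\Z)$ are counterexamples. The proof uses a gauge on the dual of an operator system to replace bounded finite rank maps by positive kernels. It also removes complete boundedness from the Ozawa--Popa weak compactness theorem for abelian subalgebras. As applications, we characterize amenability of a group, and property A of a graph, by the Banach space structure of an associated C*-algebra.
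\end{abstract}

\maketitle

\section{Introduction}

A Banach space has the approximation property (AP) if its identity map is a limit of finite rank operators, uniformly on compact sets. It has the bounded approximation property (BAP) if these operators can be chosen uniformly bounded. Figiel and Johnson \cite{FJ} separated the two properties by a renorming construction. Among C*-algebras, $B(H)$ fails the AP by a theorem of Szankowski \cite{Sz}, while Haagerup \cite{H79} showed that the non-nuclear algebra $C^*_r(\mathbb F_2)$ has the BAP with constant one.

Much more is known for completely bounded maps. Haagerup \cite{H16} proved that $C^*_r(\Z^2\rtimes\SL_2(\Z))$ fails the completely bounded approximation property, although it has the operator space approximation property by work of Haagerup--Kraus \cite{HK}. Ozawa--Popa \cite{OP} and Ozawa \cite{Oz} found a general obstruction behind such examples, namely the failure of weak compactness. These arguments do not rule out approximations which are merely bounded. The examples of Pisier \cite{Pi} and Huang--Xu \cite{HX} in the Banach space setting come instead from biduals and ultraproducts. The AP and the BAP have recently been separated for Lipschitz-free spaces \cite{OAI} and for dual spaces \cite{Ma}. To our knowledge, it has remained open whether they differ for C*-algebras or for preduals of von Neumann algebras.

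In this paper, we show that they differ in both classes. We write $L(\Gamma)$ for the von Neumann algebra of a discrete group $\Gamma$ and $A(\Gamma)=L(\Gamma)_*$ for its Fourier algebra.

\begin{theorem}\label{thm: main}
Let $\Gamma$ be $\Z^2\rtimes\SL_2(\Z)$ or $(\Z/2)\wr\mathbb F_2$. Then the Banach spaces $C^*_r(\Gamma)$ and $A(\Gamma)$ have the AP and fail the BAP. There is also a simple separable unital C*-algebra with a unique trace which has the AP and fails the BAP.
\end{theorem}

\noindent The reason is that the obstruction of Ozawa and Popa is already visible to bounded maps. For amenable subalgebras, the next statement was proved in \cite{OP} under the weak-$*$ completely contractive approximation property, and in \cite{Oz} under its completely bounded version. We treat only abelian subalgebras, but our hypothesis involves no matrix norms.

\begin{theorem}\label{thm: weakly compact}
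Let $M$ be a von Neumann algebra with a faithful normal tracial state, and suppose that $M_*$ has the BAP. Then the normalizer of every abelian von Neumann subalgebra $A\subseteq M$ acts weakly compactly on $A$.
\end{theorem}

The same method shows that, in two familiar families of C*-algebras, nuclearity depends only on the underlying Banach space up to isomorphism.

\begin{theorem}\label{thm: characterizations}
\leavevmode
\begin{enumerate}
\item A countable group $\Gamma$ is amenable if and only if $C^*_r((\Z/2)\wr\Gamma)$ has the BAP.
\item A connected graph $X$ of bounded degree has property A if and only if its uniform Roe algebra $C^*_u(X)$ has the BAP.
\end{enumerate}
\end{theorem}

\noindent The completely bounded version of (1) is in \cite{OP,Oz}. The closest earlier result to (2) is Sako's theorem \cite{Sa} that exactness and local reflexivity of $C^*_u(X)$, as an operator space, each characterize property A.

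Our estimates are phrased in terms of a gauge resembling that of Russell \cite{Ru}, who replaces the norm on an ordered operator space by a one-sided gauge. On the dual of an operator system, his gauge is the least multiple of a matrix state which dominates a given matrix of functionals. In ours, the dominating state is scalar. A finite rank map on a crossed product gives a family of signed kernels indexed by the group. After localization, the noncommutative Grothendieck inequality bounds the gauge of this family, both as a row and as a column. We thus obtain two positive kernels which dominate the family. If the map is close to the identity, one of them must overlap with the translates of the other. Taking square roots then yields almost invariant vectors of the kind introduced in \cite{OP}.

Section 2 collects background. The gauge is studied in Section 3, and the almost invariant vectors are constructed in Section 4. Sections 5 and 6 treat groups and uniform Roe algebras.

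\section{Preliminaries}

In this section, we state two known theorems and describe the setting for our arguments. The first theorem is the little Grothendieck inequality for C*-algebras, which goes back to Pisier.

\begin{theorem}[Haagerup, {\cite[Appendix]{H85}}]
If $R$ is a bounded linear map from a C*-algebra $B$ to a Hilbert space, then there are states $\varphi,\psi$ on $B$ such that $\|R(b)\|^2\le\|R\|^2(\varphi(b^*b)+\psi(bb^*))$ for all $b\in B$.
\end{theorem}

Let $T:B\to B$ be bounded, where $B\subseteq B(H)$. Applying the theorem to $b\mapsto T(b)\xi$ and to $b\mapsto T(b^*)^*\xi$ for unit vectors $\xi$, we get
\begin{equation}\label{eqn: GT}
\max\Big(\Big\|\sum T(b_i)^*T(b_i)\Big\|,\Big\|\sum T(b_i)T(b_i)^*\Big\|\Big)\le\|T\|^2\Big(\Big\|\sum b_i^*b_i\Big\|+\Big\|\sum b_ib_i^*\Big\|\Big).
\end{equation}

To avoid a clash of terminology, we call a discrete group an \textbf{HK group} if it has the approximation property of Haagerup and Kraus.

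\begin{theorem}[Haagerup--Kraus, \cite{HK}]\label{thm: HK}
Amenable groups and virtually free groups are HK groups, and an extension of an HK group by an HK group is an HK group. If $\Gamma$ is an HK group, then
\begin{enumerate}
\item there is a net of bounded finite rank maps $T$ on $C^*_r(\Gamma)$ such that $T\otimes\mathrm{id}\to\mathrm{id}$ pointwise in norm on $C^*_r(\Gamma)\otimes_{\min}K(\ell^2)$;
\item there is a net of normal finite rank maps $T$ on $L(\Gamma)$ such that $T\otimes\mathrm{id}\to\mathrm{id}$ pointwise weak-$*$ on $L(\Gamma)\bar\otimes B(\ell^2)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem: AP}
It is a standard consequence that $C^*_r(\Gamma)$ and $A(\Gamma)$ have the AP. Indeed, (1) applied to diagonal matrices gives uniform convergence on null sequences, and hence on compact sets. Similarly, (2) gives $\sum\omega_k(T(x_k))\to\sum\omega_k(x_k)$ whenever $x_k\in L(\Gamma)$ and $\omega_k\in A(\Gamma)$ satisfy $\sup\|x_k\|<\infty$ and $\sum\|\omega_k\|<\infty$. This verifies Grothendieck's criterion \cite[Theorem 1.e.4]{LT} for $A(\Gamma)$.
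\end{remark}

The following definition covers all of our applications.

\begin{definition}
A \textbf{normalizer system} $(B,D,G,m,E)$ consists of the following data.
\begin{enumerate}
\item A unital C*-algebra $B$ and a unital abelian C*-subalgebra $D=C(\Omega)$.
\item A group $G$ of unitaries of $B$ which normalize $D$. It acts on $\Omega$ by $ufu^*=f\circ u^{-1}$.
\item A $G$-invariant Radon probability measure $m$ on $\Omega$ such that, for each $u\in G$, the boundary of the fixed point set of $u$ is $m$-null.
\item A unital completely positive map $E:B\to L^\infty(m)$ such that $E(f)=f$ for $f\in D$, and $E(ubu^*)=E(b)\circ u^{-1}$ for $u\in G$ and $b\in B$.
\end{enumerate}
We set $\tau(b)=\int E(b)\,dm$. The system is \textbf{$C$-approximable} if there is a net of finite rank maps $T:B\to B$ with $\|T\|\le C$ and $\tau(T(b)c)\to\tau(bc)$ for all $b,c\in B$.
\end{definition}

The map $E$ is a $D$-bimodule map, since $D$ lies in its multiplicative domain. Its range is abelian, so $|E(bc^*)|^2\le E(bb^*)E(cc^*)$. The state $\tau$ need not be a trace.

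A system is $C$-approximable for some $C$ whenever $B$ has the BAP. Taking adjoints, the same holds, with normal maps $T$, if $B$ is a von Neumann algebra, $\tau$ is normal, and $B_*$ has the BAP.

\begin{example}\label{ex: groups}
Let $A$ be a countable abelian subgroup of a discrete group $\Gamma$. Let $G\subseteq\Gamma$ be a subgroup which normalizes $A$ and acts essentially freely on the dual group $\widehat A$ with its Haar measure $m$. Take $B=C^*_r(\Gamma)$ or $B=L(\Gamma)$, take $D=C^*_r(A)=C(\widehat A)$, and let $E$ be given by the trace preserving expectation onto $L(A)$. This is a normalizer system.
\end{example}

\begin{example}\label{ex: vN}
Let $A\subseteq M$ be as in Theorem \ref{thm: weakly compact}. Take $B=M$ and $D=A$, let $G$ be the normalizer of $A$, and let $m$ and $E$ come from the trace. Then $L^\infty(m)=A$. Condition (3) holds because a normal measure vanishes on closed nowhere dense sets.
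\end{example}

\section{The gauge of a family of functionals}

In this section, we use a gauge to pass from signed kernels to positive ones. Let $\mathcal S$ be an operator system and let $F:\mathcal S\to M_N$ be a bounded self-adjoint map. Define
\[ \gamma(F)=\inf\{t>0: t\sigma(\cdot)I_N-F\text{ is completely positive for some state }\sigma\text{ on }\mathcal S\}. \]
Allowing arbitrary matrix states in place of $\sigma(\cdot)I_N$ gives the gauge of \cite[Section 7]{Ru}. Our variant does not satisfy the direct sum axiom for matrix gauges. Its advantage is that a single state controls all entries of $F$.

We only need $\mathcal S=C(\Omega)$. Let $\nu$ be a Radon probability measure on $\Omega$. For a row $k=(k_1,\dots,k_n)$ of functions in $L^1(\nu)$, put
\[ |k|=\Big(\frac1n\sum_i|k_i|^2\Big)^{1/2},\qquad F_k(f)=\frac1{\sqrt n}\int f\begin{pmatrix}0&k\\k^*&0\end{pmatrix}d\nu\in M_{n+1}. \]
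We write $\gamma(k)$ for $\gamma(F_k)$.

\begin{lemma}\label{lem: gauge}
The least positive functional $\sigma$ for which $\sigma(\cdot)I_{n+1}-F_k$ is completely positive is $|k|\,d\nu$. Consequently
\[ \gamma(k)=\int|k|\,d\nu=\sup\Big\{\frac1{\sqrt n}\Big|\sum_i\int k_if_i\,d\nu\Big| : f_i\in C(\Omega),\ \sum_i|f_i|^2\le1\Big\}. \]
\end{lemma}

\begin{proof}
Positive maps on $C(\Omega)$ are completely positive. Write $\sigma=a\,d\nu+\sigma_s$ with $\sigma_s$ singular. Then $\sigma(\cdot)I_{n+1}-F_k$ is positive exactly when $a$ is almost everywhere at least the largest eigenvalue of the density of $F_k$. That eigenvalue is $|k|$. The last equality follows from the Cauchy--Schwarz inequality and Lusin's theorem.
\end{proof}

Now let a countable group act on $\Omega$ by homeomorphisms, preserving a Radon probability measure $m$ and the null sets of $\nu$. We write points of $(\Omega\times\Omega,m\times\nu)$ as $(y,x)$. The group acts isometrically on $L^1(m\times\nu)$ and unitarily on $L^2(m\times\nu)$ by
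\[ (u\cdot h)(y,x)=h(u^{-1}y,u^{-1}x)J_u(x),\qquad(\rho(u)\xi)(y,x)=\xi(u^{-1}y,u^{-1}x)J_u(x)^{1/2}, \]
where $J_u=d(u_*\nu)/d\nu$. Thus $\rho(u)\sqrt h=\sqrt{u\cdot h}$ for $h\ge0$. The constants in the next proposition do not depend on $n$, and this will be essential.

\begin{proposition}\label{prop: overlap}
Let $u_1,\dots,u_n$ be group elements, let $h_1,\dots,h_n\in L^1(m\times\nu)$, and set $h_i'=u_i^{-1}\cdot h_i$. Suppose that $\gamma(h(y,\cdot))\le L$ and $\gamma(h'(y,\cdot))\le L$ for almost every $y$. Put
\[ \eta=\frac1n\sum_i\rho(u_i)\sqrt{|h'|}. \]
Then $\int\eta(y,x)^2\,d\nu(x)\le L$ for almost every $y$. Moreover, for $f\in C(\Omega)$ with $0\le f\le1$,
\[ \Big|\frac1n\sum_i\iint f(y)h_i(y,x)\,d\nu(x)\,dm(y)\Big|^4\le L^3\|(f\otimes1)\eta\|_2^2. \]
\end{proposition}

\begin{proof}
Let $a=|h|$ and $b=|h'|$ be the dominating kernels from Lemma \ref{lem: gauge}. Their integrals in $x$ are at most $L$ for almost every $y$, and the same is true of each $u_i\cdot b$. The first claim now follows from the triangle inequality in $L^2(\nu)$.

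Wherever $h_i\ne0$, both $a$ and $u_i\cdot b$ are positive, and
\[ (f\otimes1)|h_i|=\Big(\frac{|h_i|^2}{a}\Big)^{1/4}\Big(\frac{|h_i|^2}{u_i\cdot b}\Big)^{1/4}\Big((f^2\otimes1)\sqrt a\sqrt{u_i\cdot b}\Big)^{1/2}. \]
With the convention $0/0=0$, we have
\[ \frac1n\sum_i\iint\frac{|h_i|^2}{a}=\iint a\le L,\qquad\frac1n\sum_i\iint\frac{|h_i|^2}{u_i\cdot b}=\frac1n\sum_i\iint\frac{|h_i'|^2}{b}=\iint b\le L. \]
H\"older's inequality with exponents $4,4,2$ therefore gives
\[ \Big(\frac1n\sum_i\iint(f\otimes1)|h_i|\Big)^2\le L\big\langle(f\otimes1)\sqrt a,(f\otimes1)\eta\big\rangle\le L^{3/2}\|(f\otimes1)\eta\|_2.\qedhere \]
\end{proof}

\section{Kernels of finite rank maps}

We now apply Proposition \ref{prop: overlap} to finite rank maps. Fix a normalizer system $(B,D,G,m,E)$ and a countable subgroup $G_0\subseteq G$.

Let $T=\sum_l\varphi_l(\cdot)z_l$ be a bounded finite rank map on $B$. The functionals $f\mapsto\varphi_l(fu)$, for $u\in G_0$, form a countable family of measures on $\Omega$. Choose a $G_0$-quasi-invariant Radon probability measure $\nu$ with respect to which they are all absolutely continuous. A weighted sum of $m$ and the translates of their total variations will do. In Example \ref{ex: vN}, if $T$ is normal, we take $\nu=m$. For each $u\in G_0$ there is then a kernel $k_u\in L^1(m\times\nu)$, which is a finite sum of products, such that
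\begin{equation}\label{eqn: row}
E(T(fu)u^*)(y)=\int k_u(y,x)f(x)\,d\nu(x)\qquad(f\in D).
\end{equation}
Put $k_u'=u^{-1}\cdot k_u$. Since $uf=(f\circ u^{-1})u$ and $E(u^*z)=E(zu^*)\circ u$, we also have
\begin{equation}\label{eqn: column}
E(u^*T(uf))(y)=\int k_u'(y,x)f(x)\,d\nu(x)\qquad(f\in D).
\end{equation}

\begin{definition}
Let $u_1,\dots,u_n\in G_0$, with repetitions allowed. An open set $U\subseteq\Omega$ is \textbf{admissible} if, for all $i,j$ and $e=\pm1$, the maps $u_i^e$ and $u_j^e$ either agree on $U$ or carry $U$ onto disjoint sets.
\end{definition}

Open subsets of admissible sets are admissible. A point has an admissible neighborhood unless it lies on the boundary of the fixed point set of some $u_j^{-e}u_i^e$. Hence almost every point has one.

\begin{lemma}\label{lem: local}
Let $U$ be admissible. For almost every $y$, the following holds. Whenever $\chi_1,\dots,\chi_n\in D$ are contractions vanishing off $U$,
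\[ \gamma\big((\chi_ik_{u_i}(y,\cdot))_i\big)\le\sqrt2\|T\|\quad\text{and}\quad\gamma\big((\chi_ik'_{u_i}(y,\cdot))_i\big)\le\sqrt2\|T\|. \]
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_n\in D$ vanish off $U$, with $\sum|f_i|^2\le1$. Fix $\omega\in\Omega$ and $e=\pm1$. By admissibility, those points $u_i^e\omega$ which lie in $U$ are all equal. Hence $\sum|f_i|^2\circ u_i^e\le1$. It follows that $b_i=f_iu_i$ satisfies $\sum b_ib_i^*\le1$ and $\sum b_i^*b_i\le1$. By \eqref{eqn: row} and \eqref{eqn: GT},
\[ \sum_i\Big|\int k_{u_i}(y,x)f_i(x)\,d\nu(x)\Big|^2\le E\Big(\sum_iT(b_i)T(b_i)^*\Big)(y)\le2\|T\|^2 \]
for almost every $y$. The left side depends on $(f_i)$ only through the finitely many numbers $\varphi_l(f_iu_i)$, and it does so continuously. Therefore one null set works for all $(f_i)$. Replacing $f_i$ by $\chi_if_i$, where now $f_i$ need not vanish off $U$, we obtain the first estimate from Lemma \ref{lem: gauge} and the Cauchy--Schwarz inequality. The second follows in the same way from \eqref{eqn: column}, with $b_i=u_if_i$.
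\end{proof}

We can now prove the result from which all of our theorems follow.

\begin{theorem}\label{thm: vectors}
Let $(B,D,G,m,E)$ be $C$-approximable and put $L=\sqrt2\,C$. Let $S\subseteq G$ and $\mathcal F\subseteq\{f\in D:0\le f\le1\}$ be nonempty finite sets, and let $\varepsilon>0$. Then there exist a Radon probability measure $\nu$ on $\Omega$, quasi-invariant under $G_0=\langle S\rangle$, and a nonnegative $\eta\in L^2(m\times\nu)$ such that
\begin{enumerate}
\item $\|\rho(s)\eta-\eta\|_2\le\varepsilon$ for $s\in S$;
\item $\|(f\otimes1-1\otimes f)\eta\|_2\le\varepsilon$ for $f\in\mathcal F$;
\item $\int\eta(y,x)^2\,d\nu(x)\le L$ for almost every $y$;
\item $L^3\|(f\otimes1)\eta\|_2^2\ge\tau(f)^4-\varepsilon$ for $f\in\mathcal F$.
\end{enumerate}
In Example \ref{ex: vN}, if the approximating maps are normal, we may take $\nu=m$.
\end{theorem}

\begin{proof}
Choose $p\in\mathbb N$ with $4|S|L/(2p+1)\le\varepsilon^2$. Form a list of length $4|S|$ by writing down $s,s^{-1},1,1$ for each $s\in S$. Let $u_1,\dots,u_n$ be the $n=(4|S|)^p$ products of $p$ terms from this list. Choose $\delta>0$ with $12\delta\le\varepsilon$ and $\delta\sqrt L\le\varepsilon$.

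We first construct a cutoff near the diagonal. There are pairwise disjoint admissible sets $U_1,\dots,U_r$, and functions $g_j\in D$ vanishing off $U_j$ with $0\le g_j\le1$, such that
\begin{itemize}
\item each $f\circ u_i$, for $f\in\mathcal F$, varies by at most $\delta$ on each $U_j$;
\item the function $w=\sum_jg_j^2$ satisfies $\tau(w)\ge1-\delta$.
\end{itemize}
Indeed, cover a compact set of measure greater than $1-\delta$ by finitely many admissible sets with the first property. By inner regularity, these contain disjoint compact sets of total measure greater than $1-\delta$. Shrink the admissible sets to disjoint neighborhoods of the compact sets, and apply Urysohn's lemma. Now define
\[ \theta(y,x)=\sum_jg_j(y)g_j(x),\qquad g_{ijl}=g_j\,(g_l\circ u_i^{-1}). \]

Next we choose the finite rank map. Along the approximating net,
\[ \sum_{j,l}\tau\big(T(g_{ijl}u_i)u_i^*g_{ijl}f\big)\longrightarrow\tau\big(f\,w\,(w\circ u_i^{-1})\big)\ge\tau(f)-2\delta. \]
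Fix $T$ for which the real part of the left side is at least $\tau(f)-3\delta$, for all $i$ and all $f\in\mathcal F$. Let $\nu$ and $k_u$ be associated with $T$ as above, and put
\[ h_i(y,x)=\theta(y,x)\,\theta(u_i^{-1}y,u_i^{-1}x)\,k_{u_i}(y,x)=\sum_{j,l}g_{ijl}(y)g_{ijl}(x)k_{u_i}(y,x). \]
By \eqref{eqn: row} and the choice of $T$,
\begin{equation}\label{eqn: mass}
\operatorname{Re}\iint f(y)h_i(y,x)\,d\nu(x)\,dm(y)\ge\tau(f)-3\delta\qquad(f\in\mathcal F).
\end{equation}
The function $h_i'=u_i^{-1}\cdot h_i$ is given by
\[ h_i'(y,x)=\theta(u_iy,u_ix)\,\theta(y,x)\,k'_{u_i}(y,x). \]
We have $0\le\theta\le1$. The function $\theta(y,\cdot)$ vanishes off $U_j$ if $y\in U_j$, and it is zero if $y$ lies in no $U_j$. So Lemma \ref{lem: local} shows that $h$ and $h'$ satisfy the hypotheses of Proposition \ref{prop: overlap}. Let $\eta$ be the vector defined there.

Statement (3) is part of that proposition. Statement (4) follows from it and \eqref{eqn: mass}, since $\max(t-3\delta,0)^4\ge t^4-12\delta$ for $0\le t\le1$.

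For (2), note that $|h'|$ vanishes off $\bigcup_jU_j\times U_j$. Thus $\eta$ vanishes off $\bigcup_{i,j}u_iU_j\times u_iU_j$. On this set $|f(y)-f(x)|\le\delta$ for $f\in\mathcal F$, and $\|\eta\|_2\le\sqrt L$.

For (1), observe that $\eta=P^p\sqrt{|h'|}$, where
\[ P=\frac1{4|S|}\sum_{s\in S}\big(2+\rho(s)+\rho(s)^*\big),\qquad0\le P\le1. \]
Since $(1-t)t^{2p}\le1/(2p+1)$ on $[0,1]$, we conclude that
\[ \sum_{s\in S}\|\rho(s)\eta-\eta\|_2^2=4|S|\langle(1-P)\eta,\eta\rangle\le\frac{4|S|L}{2p+1}\le\varepsilon^2.\qedhere \]
\end{proof}

Our first consequence is Theorem \ref{thm: weakly compact}. A trace preserving action on an abelian von Neumann algebra $(A,\tau)$ is \textbf{weakly compact} if there is a state $\Psi$ on $A\bar\otimes A$ which is invariant under the diagonal action and satisfies $\Psi(f\otimes g)=\tau(fg)$ for all $f,g\in A$. This is one of the equivalent conditions in \cite[Section 3]{OP}.

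\begin{proof}[Proof of Theorem \ref{thm: weakly compact}]
Apply Theorem \ref{thm: vectors} to Example \ref{ex: vN}, with $\nu=m$. Let $\Phi$ be a weak-$*$ cluster point of the functionals $\langle\,\cdot\,\eta,\eta\rangle$ on $A\bar\otimes A$, as $S$ and $\mathcal F$ increase and $\varepsilon\to0$. Then $\Phi$ is positive, and it is invariant by (1). By (3), $\Phi(f\otimes1)=\tau(fq)$ for some $q\in A$ with $0\le q\le L$, and $q$ is invariant. By (2), $\Phi(f\otimes g)=\tau(fgq)$. Applying (4) to the kernel projection of $q$ shows that $q>0$ almost everywhere.

For $t>0$, the positive functional $\Phi_t(z)=\Phi(((q+t)^{-1}\otimes1)z)$ is invariant, and $\Phi_t(f\otimes g)=\tau(fgq(q+t)^{-1})$. Any cluster point of $\Phi_t$ as $t\to0$ is the required state.
\end{proof}

For C*-algebras we have no control over $\nu$. We therefore use a spectral gap condition which is insensitive to the second tensor factor.

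\begin{definition}
Let $G$ be generated by a finite set $S$, and let $\pi$ be its Koopman representation on $L^2(m)$. An inclusion $N_0\subseteq N$ of $G$-invariant von Neumann subalgebras of $L^\infty(m)$ has \textbf{stable spectral gap} if there is $\kappa>0$ such that
\[ \sum_{s\in S}\|(\pi(s)\otimes\lambda(s))\xi-\xi\|^2\ge\kappa\|\xi\|^2 \]
for every unitary representation $\lambda$ of $G$ on a Hilbert space $K$ and every $\xi\in(L^2(N)\ominus L^2(N_0))\otimes K$.
\end{definition}

We write $E_N$ for the conditional expectation of $L^\infty(m)$ onto $N$.

\begin{corollary}\label{cor: gap}
Let $(B,D,G,m,E)$ be a normalizer system with $G$ finitely generated. Suppose that $N_0\subseteq N$ has stable spectral gap. Suppose also that some real $f\in D$ belongs to $N$ and satisfies $E_{N_0}(f)=0$ and $E_{N_0}(f^2)\ge\beta$ for a constant $\beta>0$. Then the system is not $C$-approximable for any $C$.
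\end{corollary}

\begin{proof}
We may assume that $\|f\|\le1$. Suppose the system is $C$-approximable, and apply Theorem \ref{thm: vectors} with $\mathcal F=\{1,(1+f)/2\}$. Then
\[ \|\eta\|_2^2\ge(1-\varepsilon)L^{-3},\qquad\|(f\otimes1-1\otimes f)\eta\|_2\le2\varepsilon. \]
Replace $\eta$ by $((E_N\otimes\mathrm{id})(\eta^2))^{1/2}$. This changes neither of these norms. It does not increase $\|\rho(s)\eta-\eta\|_2$, by the conditional triangle inequality and the invariance of $N$. So we may assume that $\eta\in L^2(N)\otimes L^2(\nu)$.

Let $\eta_0$ be the projection of $\eta$ onto $L^2(N_0)\otimes L^2(\nu)$. Stable spectral gap gives $\|\eta-\eta_0\|_2\le\varepsilon\sqrt{|S|/\kappa}$. The vector $(1\otimes f)\eta_0$ lies in $L^2(N_0)\otimes L^2(\nu)$, while $(f\otimes1)\eta_0$ is orthogonal to that space. Hence
\[ \sqrt\beta\,\|\eta_0\|_2\le\|(f\otimes1)\eta_0\|_2\le\|(f\otimes1-1\otimes f)\eta_0\|_2\le2\varepsilon+2\varepsilon\sqrt{|S|/\kappa}. \]
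For small $\varepsilon$, this contradicts the lower bound on $\|\eta\|_2$.
\end{proof}

\section{Group C*-algebras and Fourier algebras}

In this section, we prove Theorem \ref{thm: main} and the first part of Theorem \ref{thm: characterizations}. Both follow from one criterion.

\begin{proposition}\label{prop: groups}
Let $A,G\subseteq\Gamma$ be as in Example \ref{ex: groups}, with $A$ nontrivial. Suppose that $G$ is finitely generated and nonamenable, and that each nontrivial element of $A$ has amenable stabilizer in $G$. Then neither $C^*_r(\Gamma)$ nor $A(\Gamma)$ has the BAP.
\end{proposition}

\begin{proof}
The representation of $G$ on $L^2(\widehat A)\ominus\mathbb C=\ell^2(A\setminus\{1\})$ is a direct sum of quasi-regular representations with amenable stabilizers. So it is weakly contained in the regular representation. By Fell's absorption principle, so is its tensor product with any unitary representation. Since $G$ is nonamenable, the inclusion $\mathbb C\subseteq L^\infty(m)$ has stable spectral gap. Now apply Corollary \ref{cor: gap} with any nonzero real $f\in C(\widehat A)$ of mean zero, first to $B=C^*_r(\Gamma)$ and then to $B=L(\Gamma)$.
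\end{proof}

\begin{corollary}\label{cor: wreath}
Let $\Lambda$ and $\Gamma$ be countable groups, with $\Lambda$ nontrivial and $\Gamma$ nonamenable. Then neither $C^*_r(\Lambda\wr\Gamma)$ nor $A(\Lambda\wr\Gamma)$ has the BAP.
\end{corollary}

\begin{proof}
Choose a nontrivial cyclic subgroup $Z\subseteq\Lambda$ and a finitely generated nonamenable subgroup $G\subseteq\Gamma$. Let $A=\bigoplus_GZ$. The action of $G$ on $\widehat A=\widehat Z^{\,G}$ is a Bernoulli shift of an infinite group, so it is essentially free. Nontrivial elements of $A$ have finite stabilizers. Thus Proposition \ref{prop: groups} applies.
\end{proof}

If $\Gamma$ is amenable, then $C^*_r((\Z/2)\wr\Gamma)$ is nuclear and so has the BAP. Together with Corollary \ref{cor: wreath}, this proves Theorem \ref{thm: characterizations}(1).

\begin{proof}[Proof of Theorem \ref{thm: main}]
Each of the two groups has an abelian normal subgroup with virtually free quotient. Hence $C^*_r(\Gamma)$ and $A(\Gamma)$ have the AP, by Theorem \ref{thm: HK} and Remark \ref{rem: AP}.

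For the wreath product, the BAP fails by Corollary \ref{cor: wreath}. For $\Gamma=\Z^2\rtimes\SL_2(\Z)$, take $A=\Z^2$ and $G=\SL_2(\Z)$. The fixed points of a nontrivial element of $G$ form a proper closed subgroup of $\mathbb T^2$, which is a null set. The stabilizer of a nonzero vector is cyclic. So Proposition \ref{prop: groups} applies.

The same proposition applies to $\Gamma*\Z$, with the same $A$ and $G$. The kernel of the retraction $\Gamma*\Z\to\Gamma$ is free, so $\Gamma*\Z$ is an HK group. Finally, $C^*_r(\Gamma*\Z)$ is simple with a unique trace by the theorem of Paschke and Salinas \cite{PS} on free products.
\end{proof}

\begin{remark}
Let $\Gamma=\Z^2\rtimes\SL_2(\Z)$. By Theorem \ref{thm: main}, neither $C^*_r(\Gamma)$ nor $L^1(L(\Gamma))$ has a Schauder basis. In contrast, $L^p(L(\Gamma))$ has a basis for $1<p<\infty$ by a theorem of Junge and Ruan \cite{JR}. The II$_1$ factor $L(\Gamma)$ is QWEP, since $\Gamma$ is residually finite. It is not seemingly injective in the sense of Pisier \cite{Pi}, since that property gives the predual the BAP.
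\end{remark}

\begin{remark}
Jolissaint and Valette \cite{JV} proved that $C^*_r(\Gamma)$ has the BAP with constant one when $\Gamma$ has rapid decay with respect to a proper conditionally negative definite length function. The group $(\Z/2)\wr\mathbb F_2$ has the Haagerup property \cite{CSV}. So rapid decay cannot be omitted from their theorem, even if the constant is allowed to be arbitrary.
\end{remark}

\section{Uniform Roe algebras}

We conclude by proving the second part of Theorem \ref{thm: characterizations}. Let $X$ be a connected graph of bounded degree with its path metric $d$. The \textbf{uniform Roe algebra} $C^*_u(X)$ is the norm closure of the bounded operators of finite propagation on $\ell^2(X)$. It is nuclear if and only if $X$ has property A \cite{STY}.

For $Y\subseteq X$, let $\partial_RY=\{x\notin Y:d(x,Y)\le R\}$. Following \cite{BNSWW}, $X$ is \textbf{uniformly locally amenable} if for all $R,\alpha>0$ there is $k$ with the following property: for each nonempty finite $F\subseteq X$, some $Y\subseteq X$ of diameter at most $k$ satisfies $|\partial_RY\cap F|<\alpha|Y\cap F|$.

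\begin{theorem}[Elek, \cite{El}]\label{thm: Elek}
A uniformly locally amenable graph of bounded degree has property A.
\end{theorem}

When property A fails, we will use a random coloring of $X$ in place of the Bernoulli shift of Corollary \ref{cor: wreath}.

\begin{proof}[Proof of Theorem \ref{thm: characterizations}(2)]
If $X$ has property A, then $C^*_u(X)$ is nuclear and has the BAP. Suppose that $X$ does not have property A. By Theorem \ref{thm: Elek}, there are $R,\alpha>0$ and nonempty finite sets $F_k\subseteq X$ such that
\begin{equation}\label{eqn: expansion}
|\partial_RY\cap F_k|\ge\alpha|Y|\quad\text{whenever }Y\subseteq F_k\text{ has diameter at most }k.
\end{equation}
Call distinct points of $F_k$ adjacent, written $y\sim y'$, if $d(y,y')\le R$. By \eqref{eqn: expansion}, each component of $F_k$ has diameter greater than $k$, so $|F_k|\to\infty$. Passing to a subsequence, we may assume that $\sum_k|F_k|^{-1}<\infty$ and $|F_1\cup\dots\cup F_{k-1}|=o(|F_k|)$.

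Let $\Delta$ bound the cardinalities of the $R$-balls. Let $p:F_k\to[0,\infty)$ have support of diameter at most $k$. Applying \eqref{eqn: expansion} to the level sets of $p^2$ gives $\alpha\sum p(y)^2\le\sum_{y\sim y'}|p(y)^2-p(y')^2|$, where the second sum is over unordered pairs. The Cauchy--Schwarz inequality then gives the usual Cheeger estimate
\begin{equation}\label{eqn: Cheeger}
\sum_{y\sim y'}(p(y)-p(y'))^2\ge\kappa\sum_{y\in F_k}p(y)^2,\qquad\kappa=\frac{\alpha^2}{2\Delta}.
\end{equation}

We now construct a normalizer system. The sets $F_k'=F_k\setminus\bigcup_{j<k}F_j$ are disjoint. By greedy edge coloring, the adjacent pairs which lie within some $F_k'$ can be divided into finitely many matchings. Each matching defines an involution of $X$ which moves points by at most $R$. Let $S$ be the set of these involutions. Let $G=\langle S\rangle$, regarded as a group of permutation unitaries in $B=C^*_u(X)$, and let $D=\ell^\infty(X)=C(\beta X)$. For a free ultrafilter $\mathcal U$, define $m$ by
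\[ \int f\,dm=\lim_{k\to\mathcal U}\frac1{|F_k|}\sum_{y\in F_k}f(y). \]
This measure is invariant because $G$ preserves each $F_k'$. Let $E$ send an operator to the class of its diagonal. For $g\in G$, the points of $X$ moved by $g$ can be divided into three sets, each disjoint from its image. So the fixed point set of $g$ in $\beta X$ is clopen, and $(B,D,G,m,E)$ is a normalizer system.

Next we construct $N_0\subseteq N$. Let $\mathcal B$ be the Boolean algebra generated by the sets $\{y\in X:gy=hy\}$ for $g,h\in G$. It is countable and $G$-invariant. Given $c:X\to\{\pm1\}$ and a finite $I\subseteq X$, put $c_I=\prod_{x\in I}c(x)$. By a monomial of degree $|J|$ we mean a function
\[ y\mapsto1_Z(y)\,c_{Jy}, \]
where $J\subseteq G$ is finite, $Z\in\mathcal B$, and $g\mapsto gy$ is injective on $J$ for each $y\in Z$. Consider the product of two monomials, given by $(Z,J)$ and $(Z',J')$. After dividing $Z\cap Z'$ into finitely many sets from $\mathcal B$, it becomes a sum of monomials. These have positive degree except where $Jy=J'y$. In particular, the monomials span a $G$-invariant $*$-algebra containing $c$.

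Choose the signs $c(x)$ independently and uniformly at random. If $J$ is nonempty and $y$ is fixed, then $Jy'=Jy$ for at most $|J|$ points $y'$. So the average over $F_k$ of a monomial of positive degree has second moment at most $|J|/|F_k|$. This is summable in $k$, and there are only countably many monomials. We may therefore fix $c$ so that every monomial of positive degree has integral zero against $m$.

Let $N\subseteq L^\infty(m)$ be generated by all monomials, and $N_0$ by those of degree zero. The monomials of positive degree span a dense subspace of $L^2(N)\ominus L^2(N_0)$. Also $E_{N_0}(c)=0$ and $c^2=1$. By Corollary \ref{cor: gap}, it remains to show that $N_0\subseteq N$ has stable spectral gap.

Let $\lambda$ be a unitary representation of $G$ on $K$. By density, it suffices to consider finite sums $\xi(y)=\sum_l1_{Z_l}(y)c_{J_ly}v_l$ of monomials of positive degree with coefficients $v_l\in K$. For finite $I\subseteq X$, let $\widehat\xi(y,I)$ be the sum of those $v_l$ for which $y\in Z_l$ and $J_ly=I$. Put $p_I(y)=\|\widehat\xi(y,I)\|$. Our choice of $c$ gives
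\[ \|\xi\|^2=\lim_{k\to\mathcal U}\frac1{|F_k|}\sum_{y\in F_k}\sum_Ip_I(y)^2. \]
The same formula applies to $y\mapsto\lambda(s)\xi(sy)-\xi(y)$, whose coefficients are $\lambda(s)\widehat\xi(sy,I)-\widehat\xi(y,I)$. Hence
\[ \sum_{s\in S}\|(\pi(s)\otimes\lambda(s))\xi-\xi\|^2\ge\lim_{k\to\mathcal U}\frac1{|F_k|}\sum_I\sum_{s\in S}\sum_{y\in F_k}(p_I(sy)-p_I(y))^2. \]
All but $o(|F_k|)$ adjacent pairs in $F_k$ have the form $\{y,sy\}$, and $\sum_Ip_I(y)^2$ is bounded in $y$. So the remaining adjacent pairs may be added to the sum without changing the limit. If the elements of $\bigcup_lJ_l$ move points by at most $r$, then each $p_I$ has support of diameter at most $2r$. Applying \eqref{eqn: Cheeger} to each $p_I$, for $k\ge2r$, shows that the right side is at least $\kappa\|\xi\|^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNSWW} J. Brodzki, G. A. Niblo, J. \v{S}pakula, R. Willett, and N. Wright. Uniform local amenability. \emph{J. Noncommut. Geom.}, 7:583--603, 2013.

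\bibitem{CSV} Y. de Cornulier, Y. Stalder, and A. Valette. Proper actions of lamplighter groups associated with free groups. \emph{C. R. Math. Acad. Sci. Paris}, 346:173--176, 2008.

\bibitem{El} G. Elek. Uniform local amenability implies Property A. \emph{Proc. Amer. Math. Soc.}, 149:2573--2577, 2021.

\bibitem{FJ} T. Figiel and W. B. Johnson. The approximation property does not imply the bounded approximation property. \emph{Proc. Amer. Math. Soc.}, 41:197--200, 1973.

\bibitem{H79} U. Haagerup. An example of a non nuclear C*-algebra, which has the metric approximation property. \emph{Invent. Math.}, 50:279--293, 1979.

\bibitem{H85} U. Haagerup. The Grothendieck inequality for bilinear forms on C*-algebras. \emph{Adv. Math.}, 56:93--116, 1985.

\bibitem{H16} U. Haagerup. Group C*-algebras without the completely bounded approximation property. \emph{J. Lie Theory}, 26:861--887, 2016.

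\bibitem{HK} U. Haagerup and J. Kraus. Approximation properties for group C*-algebras and group von Neumann algebras. \emph{Trans. Amer. Math. Soc.}, 344:667--699, 1994.

\bibitem{HX} J. Huang and R. Xu. Approximation properties and local matrix structure in noncommutative $L_p$-spaces. arXiv:2611.40930, 2026.

\bibitem{JV} P. Jolissaint and A. Valette. Normes de Sobolev et convoluteurs born\'es sur $L^2(G)$. \emph{Ann. Inst. Fourier}, 41:797--822, 1991.

\bibitem{JR} M. Junge and Z.-J. Ruan. Approximation properties for noncommutative $L_p$-spaces associated with discrete groups. \emph{Duke Math. J.}, 117:313--341, 2003.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri. \emph{Classical Banach Spaces I}. Springer, 1977.

\bibitem{Ma} Ma Yicen. The approximation property without the bounded approximation property in a separable Banach space and its dual. arXiv:2611.07930, 2026.

\bibitem{OAI} OpenAI. A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces. Preprint, github.com/openai/math, 2026.

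\bibitem{Oz} N. Ozawa. Examples of groups which are not weakly amenable. \emph{Kyoto J. Math.}, 52:333--344, 2012.

\bibitem{OP} N. Ozawa and S. Popa. On a class of II$_1$ factors with at most one Cartan subalgebra. \emph{Ann. of Math.}, 172:713--749, 2010.

\bibitem{PS} W. L. Paschke and N. Salinas. C*-algebras associated with free products of groups. \emph{Pacific J. Math.}, 82:211--221, 1979.

\bibitem{Pi} G. Pisier. Seemingly injective von Neumann algebras. arXiv:2010.13743, 2020.

\bibitem{Ru} T. B. Russell. Characterizations of ordered self-adjoint operator spaces. arXiv preprint, first posted 2015, revised version.

\bibitem{Sa} H. Sako. Finite-dimensional approximation properties for uniform Roe algebras. \emph{J. London Math. Soc.}, 102:623--644, 2020.

\bibitem{STY} G. Skandalis, J.-L. Tu, and G. Yu. The coarse Baum--Connes conjecture and groupoids. \emph{Topology}, 41:807--834, 2002.

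\bibitem{Sz} A. Szankowski. $B(H)$ does not have the approximation property. \emph{Acta Math.}, 147:89--108, 1981.

\end{thebibliography}

\end{document}
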